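\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-affine algebraic structures on complex Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
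We show that an algebraic variety which is biholomorphic to $\C^n$ need not be isomorphic to affine space, and need not even be affine. More precisely, for every $n\geq 6$ the complex manifold $\C^n$ underlies uncountably many pairwise non-isomorphic non-affine varieties. The examples come from affine bundles over a contractible fourfold found by Winkelmann. Their total spaces are Stein, but not affine, because at infinity they are governed by the canonical extensions of elliptic curves. As consequences, we obtain projective compactifications of $\C^n$ in which the complement of the boundary is not affine, and an algebraic action of the additive group on $\C^7$ that is holomorphically conjugate to a translation although its ring of polynomial invariants is not finitely generated.
\end{abstract}

\maketitle

\section*{\textbf{Introduction}}

By an \emph{algebraic structure} on a complex manifold $M$ we mean an algebraic variety $X$ whose analytification $X^{\an}$ is biholomorphic to $M$. A compact manifold has at most one such structure, up to isomorphism. For open manifolds this is false: Serre observed that $(\C^\times)^2$ also underlies a surface without non-constant regular functions, see \cite[Ch.~VI, \S3]{Hartshorne}, and \cite{ABH} for a recent survey of the comparison between the algebraic and the analytic category. In this paper, we consider the uniqueness problem for the simplest open manifold: \emph{is every algebraic variety that is biholomorphic to $\C^n$ isomorphic to $\A^n$?}

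For $n=1$ the answer is clearly positive, and for $n=2$ it is positive by Ramanujam's characterisation of the affine plane \cite{Ramanujam}. In higher dimensions, the question is tied to the study of compactifications of $\C^n$, which goes back to Hirzebruch \cite{Hirzebruch} and is surveyed in \cite{PS}. For affine varieties, a positive answer has been conjectured by Zaidenberg, see \cite{Zai93,Zai99}. We are not aware of any earlier example of a non-standard algebraic structure on $\C^n$.

We show in Theorem~\ref{t:main} that the answer is negative for every $n\geq6$. In fact, \emph{$\C^n$ then carries uncountably many pairwise non-isomorphic algebraic structures, none of which is affine}. Since the examples are not affine, they do not decide Zaidenberg's conjecture. They show that its affineness hypothesis cannot be dropped.

\subsection*{Steinness via canonical extensions}
Greb and Wong \cite{GW} study the affine bundle that a K\"ahler class defines over a complex manifold, and call it the canonical extension. We take two points from their work. First, such a bundle acquires a holomorphic section after pullback to any Stein manifold, while for an algebraic section one would ask for an affine variety. Second, the total space may itself be Stein without being affine; this happens for elliptic curves, where the canonical extension is Serre's surface.

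Our plan is to find a variety $B$ carrying two affine bundles of rank one, such that the first total space is $\A^5$ and the second, $Y$, is Stein but not affine. Their fibre product is then isomorphic to $\A^6$, and at the same time biholomorphic to $Y\times\C$. The main work lies in the construction of $Y$. It is the complement of a divisor in a singular affine variety, and a punctured neighbourhood of this divisor maps to a family of cones over canonical extensions of elliptic curves. The analytic properties of canonical extensions then make $Y$ Stein, see Theorem~\ref{t:Stein}. Their algebraic properties prevent $Y$ from being affine, see Proposition~\ref{p:notaffine}, and allow us to recover an elliptic curve up to isogeny from $Y\times\A^m$, see Proposition~\ref{p:isogeny}.

\subsection*{Relation to exotic affine spaces}
The comparison of two affine bundles through their fibre product is Danielewski's trick, see \cite{Fieseler}. Our base $B$ is the quotient of a free action of the additive group on $\A^5$ discovered by Winkelmann \cite{Winkelmann} and studied further by Asok and Doran \cite{AD}. It is a non-affine variety diffeomorphic to $\C^4$, but it is not Stein. Conversely, Neeman \cite{Neeman} used Serre's surface to construct quasi-affine varieties that are Stein and not affine, but these are not contractible. The description of affine bundles by a single inhomogeneous linear equation is familiar from Brenner's work on forcing algebras and on the relation between affineness and Steinness \cite{Bre02,Bre03}. Finally, there are affine varieties that are biholomorphic without being isomorphic, among them three-dimensional spheres \cite{DF} and contractible threefolds \cite{DMP}; these papers do not identify any of their examples with $\C^n$.

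\subsection*{Compactifications and additive group actions}
We note in Proposition~\ref{p:qa} that every algebraic structure on $\C^n$ is quasi-affine, and that it is affine exactly when its ring of regular functions is finitely generated. Our examples therefore give counterexamples to Hilbert's fourteenth problem that are holomorphically trivial, see Corollary~\ref{c:action}. They also give projective compactifications of $\C^n$ whose boundary does not support an ample divisor on any model, and a holomorphically trivial degeneration of $\A^6$ to a non-affine variety, see Corollaries~\ref{c:cpt} and~\ref{c:family}.

\subsection*{Future directions}
Three dimensions are not covered by Ramanujam's theorem or by ours.

\begin{question}
Does $\C^n$ carry a non-affine algebraic structure for $n=3,4,5$?
\end{question}

Our fivefold $Y$ satisfies $Y^{\an}\times\C\cong\C^6$. So either it answers this question for $n=5$, or it is a counterexample to holomorphic cancellation. Concerning Zaidenberg's conjecture, every $\Ga$-torsor over $Y$ is biholomorphic to $\C^6$, which suggests the following.

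\begin{question}
Is every $\Ga$-torsor over $Y$ with affine total space isomorphic to $\A^6$ as a variety?
\end{question}

\section{\textbf{Preliminaries}}

Varieties are integral, separated and of finite type over $\C$. A variety is called Stein if its analytification is. We write $\OO(X)$ for the ring of regular functions on a variety $X$.

\subsection{Affine bundles}\label{s:affine}

We only need affine bundles modelled on the trivial line bundle, that is, Zariski-locally trivial torsors under the additive group $\Ga$. Over a variety $X$ these are classified by $H^1(X,\OO_X)$. Likewise, holomorphic principal $\C$-bundles over a complex manifold $M$ are classified by $H^1(M,\OO_M)$. Hence a $\Ga$-torsor is trivial if its base is affine, and it is holomorphically trivial if its base is Stein. This gives the following mixed version of Danielewski's trick.

\begin{lem}[Comparison of two affine bundles]\label{l:compare}
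Let $P\to B$ and $Y\to B$ be $\Ga$-torsors over a smooth variety $B$. Suppose that $P$ is affine and that $Y$ is Stein, and set $W:=P\times_BY$. Then $W\cong P\times\A^1$ as varieties, and the torsor $W\to Y$ is holomorphically trivial. In particular, $(Y\times\A^1)^{\an}\cong(P\times\A^1)^{\an}$.
\end{lem}

\begin{proof}
The two projections $W\to P$ and $W\to Y$ are $\Ga$-torsors. The first has an affine base and the second has a Stein base.
\end{proof}

\subsection{Stein manifolds}

We use two classical results. A holomorphic principal $\C^\times$-bundle over a Stein manifold has Stein total space \cite{MM}. Moreover, a complex manifold is Stein if and only if it has a continuous strictly plurisubharmonic exhaustion function \cite{Grauert,Narasimhan}. The usual patching by maxima turns the latter into the following criterion.

\begin{lem}[Steinness near the removed set suffices]\label{l:glue}
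Let $\overline Y\subset\C^N$ be a closed analytic subset, and let $\Delta\subset\overline Y$ be a closed subset such that $Y:=\overline Y\setminus\Delta$ is a manifold. Let $A\subset U$ be subsets of $\overline Y$ such that $U$ is open, $A$ is closed, and $\Delta$ lies in the interior of $A$. Suppose that there is a continuous plurisubharmonic function $\psi$ on $U\setminus\Delta$ which tends to $+\infty$ at every point of $\Delta$. Then $Y$ is Stein.
\end{lem}

\begin{proof}
Let $\rho$ be the restriction to $\overline Y$ of the squared Euclidean norm. The boundary $\partial A$ of $A$ in $\overline Y$ is closed and is contained in $U\setminus\Delta$. Therefore $\psi$ is bounded on each of the compact sets $\partial A\cap\{\rho\leq c\}$, and we may choose an increasing convex function $\chi\geq0$ with $\chi\circ\rho>\psi$ on $\partial A$. Define
\[
\Phi:=\begin{cases}\max(\psi,\chi\circ\rho)&\text{on }A\setminus\Delta,\\ \chi\circ\rho&\text{on }Y\setminus A.\end{cases}
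\]
Near every point of $\partial A$ we have $\Phi=\chi\circ\rho$. So $\Phi$ is continuous and plurisubharmonic on $Y$, and $\Phi+\rho$ is strictly plurisubharmonic. A sublevel set of $\Phi+\rho$ is closed in $Y$, is bounded in $\C^N$, and has no accumulation point in $\Delta$. Hence it is compact.
\end{proof}

\section{\textbf{Canonical extensions of elliptic curves}}\label{s:elliptic}

\subsection{A quartic model}

Let $q\in\C[x,y]$ be a binary quartic form with four distinct roots in $\PP^1$, and let
\[
E_q:=\{[x:y:t]\in\PP(1,1,2)\mid t^2=q(x,y)\}.
\]
This is a smooth curve of genus one, and every such curve arises in this way. We denote by $L$ the pullback of $\OO_{\PP^1}(1)$ under the double cover $[x:y]\colon E_q\to\PP^1$. Set
\begin{equation}\label{e:S}
S_q:=\{[x:y:a:b]\in\PP^3\mid (xa+yb)^2=q(x,y),\ (x,y)\neq(0,0)\},
\end{equation}
and define $\pi\colon S_q\to E_q$ by $t=xa+yb$. Since $x$ and $y$ have no common zero on $S_q$, we have $\OO_{\PP^3}(1)|_{S_q}\cong\pi^*L$.

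\begin{lem}\label{l:torsor}
The action $\lambda\cdot(a,b)=(a+\lambda y,\,b-\lambda x)$ makes $\pi\colon S_q\to E_q$ a non-trivial $\Ga$-torsor.
\end{lem}

\begin{proof}
For fixed $(x,y,t)$ with $(x,y)\neq(0,0)$, the solutions $(a,b)$ of $xa+yb=t$ form one free orbit. We have the section $(t/x,0)$ over $\{x\neq0\}$ and the section $(0,t/y)$ over $\{y\neq0\}$. They differ by $\lambda=t/(xy)$. This cocycle is the standard generator of the second summand in
\[
H^1(E_q,\OO_{E_q})=H^1(\PP^1,\OO_{\PP^1})\oplus t\cdot H^1(\PP^1,\OO_{\PP^1}(-2)).\qedhere
\]
\end{proof}

\begin{rmk}
As $\Omega^1_{E_q}$ is trivial and $H^1(E_q,\Omega^1_{E_q})$ is spanned by a K\"ahler class, Lemma~\ref{l:torsor} identifies $S_q$ with the canonical extension of $E_q$ in the sense of \cite{GW}, that is, with Serre's surface.
\end{rmk}

The next lemma is well known. It contains all the algebraic information on $S_q$ that we will need.

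\begin{lem}[Regular sections]\label{l:sections}
We have $\OO(S_q)=\C$, and $H^0(S_q,\pi^*L^{-j})=0$ for all $j\geq1$.
\end{lem}

\begin{proof}
The two local sections above give fibre coordinates $w_x$ and $w_y$ with $w_y=w_x+t/(xy)$. A non-zero regular section of $\pi^*L^k$ is a polynomial in $w_x$ over $\{x\neq0\}$ and a polynomial in $w_y$ over $\{y\neq0\}$, with coefficients that are sections of $L^k$. The two polynomials have the same degree $m$, and their leading coefficients glue to a non-zero section of $L^k$ on $E_q$. Hence $k\geq0$.

If $k=0$, the leading coefficient is constant, and we may assume that it is $1$. If moreover $m\geq1$, the next coefficients $c_x$ and $c_y$ satisfy $c_x-c_y=m\,t/(xy)$. This contradicts Lemma~\ref{l:torsor}.
\end{proof}

\subsection{Steinness in families}

Choose $\varepsilon>0$ such that
\[
q_{\alpha,\beta}:=q+\alpha x^4+\beta y^4
\]
has four distinct roots for all $(\alpha,\beta)$ in the bidisc $D:=\{|\alpha|<\varepsilon,\ |\beta|<\varepsilon\}$. Let $\mathcal S\to\mathcal E\to D$ be the holomorphic family with fibres $S_{q_{\alpha,\beta}}\to E_{q_{\alpha,\beta}}$, and let
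\begin{equation}\label{e:T}
\mathcal T:=\{(\alpha,\beta,x,y,a,b)\in D\times\C^4\mid (xa+yb)^2=q_{\alpha,\beta}(x,y),\ (x,y)\neq(0,0)\}
\end{equation}
be the corresponding family of punctured cones. For a single curve, the first statement of the following proposition is Serre's observation, cf.\ \cite[\S2.3]{GW}.

\begin{prop}\label{p:family}
The manifold $\mathcal S$ is biholomorphic to $D\times(\C^\times)^2$, and $\mathcal T$ is Stein.
\end{prop}

\begin{proof}
Since $D$ is simply connected, a root of $q$ extends to a holomorphic family of roots, so $p\colon\mathcal E\to D$ has a section. Hence there is a holomorphic map $\tau$ from $D$ to the upper half plane such that $\mathcal E=(D\times\C)/\Z^2$, where $(m,n)$ acts by $(s,\zeta)\mapsto(s,\zeta+m+n\tau(s))$. Consider the principal $\C$-bundle $\mathcal S_0:=(D\times\C\times\C)/\Z^2$ over $\mathcal E$ defined by the action
\[
(s,\zeta,w)\longmapsto(s,\ \zeta+m+n\tau(s),\ w+n).
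\]
The map $(s,\zeta,w)\mapsto\bigl(s,e^{2\pi i(\zeta-\tau(s)w)},e^{2\pi iw}\bigr)$ induces a biholomorphism $\mathcal S_0\cong D\times(\C^\times)^2$. In particular, $\mathcal S_0$ contains no compact curve, so it is non-trivial over every fibre of $p$. The bundle $\mathcal S$ is also non-trivial over every fibre of $p$, by Lemma~\ref{l:torsor} and GAGA.

Since $D$ is Stein, we have $H^1(\mathcal E,\OO_{\mathcal E})=H^0(D,R^1p_*\OO_{\mathcal E})$. The sheaf $R^1p_*\OO_{\mathcal E}$ is a line bundle whose formation commutes with base change. The classes of $\mathcal S$ and $\mathcal S_0$ are nowhere vanishing sections of it, so they differ by a nowhere vanishing holomorphic function on $D$. Multiplying local fibre coordinates by this function gives a biholomorphism $\mathcal S_0\cong\mathcal S$.

Finally, $\mathcal T\to\mathcal S$ is a principal $\C^\times$-bundle over a Stein manifold.
\end{proof}

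\section{\textbf{A contractible Stein variety that is not affine}}

\subsection{Winkelmann's quotient}

Consider the smooth affine quadric
\[
Q:=\{(x,y,a,b,z)\in\A^5\mid xa+yb=z(1+z)\}.
\]
The locus $\{x=y=0\}$ in $Q$ consists of two disjoint planes, on which $z=0$ and $z=-1$, respectively. We remove the first of them and set
\[
\Sigma:=\{x=y=z=0\}\subset Q,\qquad B:=Q\setminus\Sigma.
\]
The following is due to Winkelmann \cite{Winkelmann}, see also \cite{AD}. We include the short proof.

\begin{lem}\label{l:wink}
There is a $\Ga$-torsor $P\to B$ with $P\cong\A^5$.
\end{lem}

\begin{proof}
Set $\xi:=(x,y,z)$ and $\eta:=(a,b,-1-z)$. Then $B$ is defined by the conditions $\xi\cdot\eta=0$ and $\xi\neq0$. Let $P\subset B\times\A^3$ be defined by $\xi\times p=\eta$, where $p=(p_1,p_2,p_3)$ and $\times$ denotes the cross product. Since $\xi$ vanishes nowhere on $B$, its Koszul complex is exact. Hence $P\to B$ is a torsor under the action $p\mapsto p+\lambda\xi$.

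Written out, the equations of $P$ are
\[
z=yp_1-xp_2-1,\qquad a=yp_3-zp_2,\qquad b=zp_1-xp_3.
\]
They express $z$, $a$ and $b$ as polynomials in $x,y,p_1,p_2,p_3$. They also imply $\xi\cdot\eta=0$, and they imply $\xi\neq0$, because $x=y=0$ forces $z=-1$. So $(x,y,p_1,p_2,p_3)\colon P\to\A^5$ is an isomorphism.
\end{proof}

\subsection{Definition of the second affine bundle}\label{s:def}

Fix a quartic $q$ as in Section~\ref{s:elliptic}, and put
\[
F:=(xa+yb)^2-q(x,y)\in\OO(Q).
\]
We cover $Q$ by the affine open subsets $Q_1:=\{z\neq-1\}$ and $Q_2:=\{z\neq0\}$, and define
\begin{equation}\label{e:Y1}
\overline Y_1:=\{x^5u+y^5v=F\}\subset Q_1\times\A^2_{u,v},\qquad Y_2:=Q_2\times\A^1_w.
\end{equation}
On $Q_{12}:=Q_1\cap Q_2$ the function $xa+yb$ is invertible, so $x^5$ and $y^5$ generate the unit ideal there. Choose $u_0,v_0\in\OO(Q_{12})$ with $x^5u_0+y^5v_0=F$. Then
\[
(u,v)=(u_0+y^5w,\ v_0-x^5w)
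\]
identifies the parts of $Y_2$ and of $\overline Y_1$ that lie over $Q_{12}$. Glueing along this identification, we obtain a scheme $\overline Y_q$ with an affine morphism of finite type to $Q$. In particular, $\overline Y_q$ is affine.

\begin{defn}\label{d:Y}
Let $\Delta\subset\overline Y_q$ be the preimage of $\Sigma$. We set $Y_q:=\overline Y_q\setminus\Delta$.
\end{defn}

Note that $\Delta$ is contained in $\overline Y_1$, where it is the common zero set of $x$ and $y$. As $F$ vanishes on $\Sigma$, we have $\Delta=\Sigma\times\A^2$.

\begin{lem}\label{l:Ytorsor}
The morphism $Y_q\to B$ is a $\Ga$-torsor. In particular, $Y_q$ is a smooth quasi-affine variety of dimension five, and $Y_q^{\an}$ is contractible.
\end{lem}

\begin{proof}
The actions $(u,v)\mapsto(u+\lambda y^5,v-\lambda x^5)$ and $w\mapsto w+\lambda$ agree over $Q_{12}$. The three open sets $Q_1\cap\{x\neq0\}$, $Q_1\cap\{y\neq0\}$ and $Q_2$ cover $B$. Over them we have equivariant trivialisations with fibre coordinates $-v/x^5$, $u/y^5$ and $w$, respectively. Finally, $Y_q^{\an}$ and $P^{\an}\cong\C^5$ are both homotopy equivalent to $B^{\an}$.
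\end{proof}

The hypersurface $\overline Y_1$ is Cohen--Macaulay of pure dimension five, and $\Delta$ has dimension four. So $\overline Y_q$ is an affine variety in which $Y_q$ is dense.

\subsection{Steinness}

The exponent $5$ in \eqref{e:Y1} was chosen so that near $\Delta$ the defining equation can be read as a small perturbation of the quartic $q$.

\begin{thm}\label{t:Stein}
The variety $Y_q$ is Stein.
\end{thm}

\begin{proof}
Embed $\overline Y_q$ as a closed subvariety of some $\C^N$. With $\varepsilon$ as in Section~\ref{s:elliptic}, consider the following subsets of $\overline Y_1$:
\begin{align*}
U&:=\{|z|<\tfrac12,\ |xu|<\varepsilon,\ |yv|<\varepsilon\},\\
A&:=\{|z|\leq\tfrac14,\ |xu|\leq\tfrac\varepsilon2,\ |yv|\leq\tfrac\varepsilon2\}.
\end{align*}
Then $U$ is open in $\overline Y_q^{\an}$. The set $A\subset U$ is closed in $\overline Y_q^{\an}$, because the closed subset $\{|z|\leq\frac14\}$ of $\overline Y_q^{\an}$ is contained in $\overline Y_1$. The functions $z$, $xu$ and $yv$ vanish on $\Delta$, so $\Delta$ lies in the interior of $A$.

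On $U\setminus\Delta$ we have $(x,y)\neq(0,0)$, and the equation of $\overline Y_1$ reads
\[
(xa+yb)^2=q(x,y)+(xu)\,x^4+(yv)\,y^4.
\]
Comparing with \eqref{e:T}, we obtain a holomorphic map
\[
g:=(xu,\,yv,\,x,\,y,\,a,\,b)\colon U\setminus\Delta\longrightarrow\mathcal T.
\]
By Proposition~\ref{p:family}, the manifold $\mathcal T$ has a continuous plurisubharmonic exhaustion function $\psi_0$. Along any sequence in $U\setminus\Delta$ that converges to a point of $\Delta$, we have $(x,y)\to(0,0)$. The image of such a sequence under $g$ therefore leaves every compact subset of $\mathcal T$. So the plurisubharmonic function $\psi_0\circ g$ tends to $+\infty$ at every point of $\Delta$, and we conclude by Lemma~\ref{l:glue}.
\end{proof}

\subsection{Non-affineness}\label{s:nonaffine}

We test $Y_q$ against a cone over $S_q$. Let
\[
C_q:=\{(\ell,(x,y,a,b))\in S_q\times\A^4\mid (x,y,a,b)\in\ell\}
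\]
be the total space of the tautological line bundle $\OO_{\PP^3}(-1)|_{S_q}\cong\pi^*L^{-1}$, and set
\[
N_q:=\{z(1+z)=xa+yb,\ z\neq-1,\ z\neq-\tfrac12\}\subset C_q\times\A^1_z.
\]
The projection $N_q\to C_q$ is \'etale, so $N_q$ is smooth. The preimage of the zero section maps isomorphically onto the zero section. We therefore regard $S_q$ as a smooth divisor in $N_q$, with
\begin{equation}\label{e:normal}
\OO_{N_q}(S_q)|_{S_q}\cong\pi^*L^{-1}.
\end{equation}
By \eqref{e:S}, the function $F$ vanishes on $N_q$, and the common zero set of $x$ and $y$ on $N_q$ is $S_q$. Setting $u=v=0$, we thus obtain a morphism
\begin{equation}\label{e:iota}
\iota_q\colon N_q\longrightarrow\overline Y_1\subset\overline Y_q\qquad\text{with}\qquad\iota_q^{-1}(\Delta)=S_q\ \text{ as sets}.
\end{equation}

\begin{lem}[Extension across $S_q$]\label{l:extend}
Every morphism from $N_q\setminus S_q$ to an affine variety extends to $N_q$, and the extension contracts $S_q$ to a point.
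\end{lem}

\begin{proof}
It suffices to consider a regular function $f$ on $N_q\setminus S_q$. Suppose that $f$ has a pole of order $j\geq1$ along $S_q$. By \eqref{e:normal}, its leading coefficient is then a non-zero section of $\pi^*L^{-j}$, which contradicts Lemma~\ref{l:sections}. So $f$ is regular on $N_q$. By the same lemma, it is constant on $S_q$.
\end{proof}

\begin{prop}\label{p:notaffine}
For every $m\geq0$, the morphism $(\iota_q,0)\colon N_q\setminus S_q\to Y_q\times\A^m$ does not extend to any neighbourhood of $S_q$. In particular, $Y_q\times\A^m$ is not affine.
\end{prop}

\begin{proof}
As a morphism to $\overline Y_q\times\A^m$, any extension coincides with $(\iota_q,0)$. By \eqref{e:iota}, it therefore maps $S_q$ into $\Delta\times\A^m$, which is disjoint from $Y_q\times\A^m$. The second statement now follows from Lemma~\ref{l:extend}.
\end{proof}

\section{\textbf{Algebraic structures on $\C^n$}}

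\subsection{Existence and distinction}

We can now state our main result.

\begin{thm}\label{t:main}
Let $n\geq6$, and set $X_q:=Y_q\times\A^{n-5}$.
\begin{enumerate}[(a)]
\item The variety $X_q$ is biholomorphic to $\C^n$.
\item The variety $X_q$ is not affine. In particular, it is not isomorphic to $\A^n$.
\item If $X_q$ and $X_{q'}$ are isomorphic, then $E_q$ and $E_{q'}$ are isogenous.
\end{enumerate}
Consequently, $\C^n$ carries uncountably many pairwise non-isomorphic non-affine algebraic structures.
\end{thm}

\begin{proof}
By Lemmata~\ref{l:wink} and~\ref{l:Ytorsor} and Theorem~\ref{t:Stein}, the torsors $P\to B$ and $Y_q\to B$ satisfy the assumptions of Lemma~\ref{l:compare}. Hence
\begin{equation}\label{e:W}
W_q:=P\times_BY_q\cong\A^6\qquad\text{and}\qquad W_q^{\an}\cong Y_q^{\an}\times\C.
\end{equation}
This proves (a). Statement (b) is contained in Proposition~\ref{p:notaffine}, and (c) is Proposition~\ref{p:isogeny} below. For the last assertion, recall that every elliptic curve is of the form $E_q$, and that each isogeny class contains only countably many isomorphism classes.
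\end{proof}

It remains to see how the elliptic curve is recovered from the variety.

\begin{prop}\label{p:isogeny}
If $Y_{q'}\times\A^m\cong Y_q\times\A^m$ for some $m\geq0$, then there is a non-constant morphism $E_{q'}\to E_q$.
\end{prop}

\begin{proof}
Let $\varphi\colon Y_{q'}\times\A^m\to Y_q\times\A^m$ be an isomorphism, and write $N:=N_{q'}$ and $S:=S_{q'}$. By Lemma~\ref{l:extend}, the composition $\varphi\circ(\iota_{q'},0)$ extends to a morphism
\[
j\colon N\longrightarrow\overline Y_q\times\A^m
\]
that contracts $S$ to a point. If this point lay in $Y_q\times\A^m$, then $\varphi^{-1}\circ j$ would contradict Proposition~\ref{p:notaffine}. So it lies in $\Delta\times\A^m$.

Replace $N$ by an open neighbourhood of $S$ that is mapped into $\overline Y_1\times\A^m$. In the rest of the proof, $x$, $y$, $u$, $v$ and $t:=xa+yb$ denote the pullbacks under $j$ of these functions on $\overline Y_1\subset\overline Y_q$. They are regular on $N$, the common zero set of $x$ and $y$ is exactly $S$, and
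\begin{equation}\label{e:rel}
t^2=q(x,y)+x^5u+y^5v.
\end{equation}

By Hironaka's principalisation theorem \cite{Hironaka}, there is a composition $\sigma\colon\widetilde N\to N$ of blow-ups, with smooth centres lying over $S$, such that the ideal $(x,y)$ becomes invertible on $\widetilde N$. Its zero set is $\Gamma:=\sigma^{-1}(S)$. Where $x$ generates this ideal, write $y=rx$ with $r$ regular. Then \eqref{e:rel} becomes
\[
(t/x^2)^2=q(1,r)+x\,(u+r^5v).
\]
As $\widetilde N$ is normal, $t/x^2$ is regular there, and along $\Gamma$ we have $(t/x^2)^2=q(1,r)$. The same argument applies where $y$ is a generator. Hence $[x:y:t]$ defines a morphism $h\colon\Gamma\to E_q$.

Let $\widetilde S\subset\Gamma$ be the strict transform of $S$. It is birational to $S$, and hence to $E_{q'}\times\PP^1$. Since $E_q$ contains no rational curve, $h|_{\widetilde S}$ factors through a rational map $E_{q'}\dashrightarrow E_q$, which is necessarily a morphism. It suffices to show that $h|_{\widetilde S}$ is not constant.

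Suppose that it is constant. Each blow-up is a projective bundle over its centre, so any two points of a fibre of $\sigma$ are joined by a chain of rational curves in that fibre. Thus $h$ is constant on each fibre of $\sigma$ over $S$. Every such fibre meets $\widetilde S$, so $h$ is constant on all of $\Gamma$, say with value $[x_0:y_0:t_0]$.

Choose a linear combination $f$ of $x$ and $y$ that does not vanish at $(x_0,y_0)$. Then $f$ generates the ideal $(x,y)$ on an open neighbourhood of $\Gamma$. Since $\sigma$ is proper, this neighbourhood contains $\sigma^{-1}(V)$ for some open neighbourhood $V$ of $S$ in $N$. So the divisor of $f$ on $V$ is $dS$ for some $d\geq1$, and $\OO_N(dS)|_S$ is trivial. By \eqref{e:normal}, this says that $\pi^*L^{-d}$ is trivial on $S$, which contradicts Lemma~\ref{l:sections}.
\end{proof}

\subsection{Regular functions}

The varieties $X_q$ are quasi-affine. The next result shows that this is forced, and it relates affineness to finite generation. The two arguments are known: for the vanishing of the Picard group compare \cite{Gurjar}, and the second statement is a special case of a theorem of Neeman \cite{Neeman}.

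\begin{prop}\label{p:qa}
Let $X$ be a variety that is biholomorphic to $\C^n$. Then $X$ is quasi-affine. It is affine if and only if $\OO(X)$ is a finitely generated $\C$-algebra.
\end{prop}

\begin{proof}
The variety $X$ is smooth. Let $\overline X$ be a smooth completion. The restriction map $H^1(\overline X^{\an},\C)\to H^1(X^{\an},\C)=0$ is injective, so $H^1(\overline X,\OO_{\overline X})=0$. Therefore $\Pic\overline X$ is finitely generated, and so is its quotient $\Pic X$. For every prime $l$, the Kummer sequence embeds $\Pic X/l\Pic X$ into $H^2(X^{\an},\Z/l)=0$. It follows that $\Pic X=0$. The complement of a non-empty affine open subset of $X$ is a divisor, and hence is the zero set of a regular function. So $X$ is quasi-affine.

Now suppose that $\OO(X)$ is finitely generated. Then $X$ is open in the normal affine variety $X':=\Spec\OO(X)$. If the complement contained a prime divisor $H$, then a global section of $\OO_{X'}(H)$ not belonging to $\OO_{X'}$ would be a regular function on $X$ but not on $X'$, which is absurd. So the complement has codimension at least two, and every holomorphic function on $X$ extends to $X'$. As $X^{\an}$ is holomorphically convex, we conclude that $X=X'$. The converse is clear.
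\end{proof}

\begin{cor}\label{c:action}
There is an algebraic $\Ga$-action on $\A^7$ which is conjugate to a translation by a holomorphic automorphism of $\C^7$, and whose ring of polynomial invariants is not finitely generated.
\end{cor}

\begin{proof}
By \eqref{e:W}, we have a $\Ga$-torsor $\A^7\cong W_q\times\A^1\to Y_q\times\A^1$. It is holomorphically trivial, and its base is biholomorphic to $\C^6$. Its ring of invariants is $\OO(Y_q\times\A^1)$, which is not finitely generated by Theorem~\ref{t:main} and Proposition~\ref{p:qa}.
\end{proof}

\subsection{Compactifications and degenerations}

\begin{cor}\label{c:cpt}
For every $n\geq6$, there are a rational projective manifold $\overline X$ and a simple normal crossings divisor $H\subset\overline X$ such that $\overline X\setminus H$ is biholomorphic to $\C^n$, but is not an affine variety. In particular, neither $H$ nor its preimage under any blow-up with centre in $H$ is the support of an effective ample divisor.
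\end{cor}

\begin{proof}
Take a smooth projective completion of $X_q$ with simple normal crossings boundary. It is rational, because $X_q$ is birational to $Q\times\A^{n-4}$. The complement of an effective ample divisor is affine, so the claim follows from Theorem~\ref{t:main}.
\end{proof}

\begin{cor}\label{c:family}
There is a smooth morphism of varieties $\mathcal W\to\A^1$ whose fibres over all $s\neq0$ are isomorphic to $\A^6$, whose fibre over $0$ is not affine, and whose analytification is isomorphic over $\C$ to the projection $\C^6\times\C\to\C$.
\end{cor}

\begin{proof}
Let $c\in H^1(Y_q,\OO_{Y_q})$ be the class of the torsor $W_q\to Y_q$, and let $\mathcal W\to Y_q\times\A^1_s$ be the $\Ga$-torsor with class $s\cdot c$. Its fibre over $s\neq0$ is isomorphic to $W_q\cong\A^6$, and its fibre over $s=0$ is $Y_q\times\A^1$. Since $Y_q\times\A^1_s$ is Stein, the torsor is holomorphically trivial. We conclude using \eqref{e:W}.
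\end{proof}

\end{document}
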